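\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,geometry,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\mb}{\mathbb}
\newcommand{\mc}{\mathcal}
\newcommand{\mk}{\mathfrak}
\newcommand{\ms}{\mathsf}
\newcommand{\eps}{\varepsilon}
\newcommand{\La}{\Lambda}
\DeclareMathOperator{\Area}{Area}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator*{\avg}{avg}

\title[Minimal surfaces in prescribed homology classes]{Infinitely many minimal surfaces of higher codimension in prescribed homology classes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that every closed Riemannian manifold of dimension at least four contains infinitely many closed immersed minimal surfaces. Nothing is assumed about the metric or the topology, and the surfaces have no branch points. They can be chosen connected, in any prescribed homology class, and asymptotically dense. We also show that closed minimal surfaces equidistribute for every metric.
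\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background and motivations}
A basic problem about the area functional is to decide how many critical points it must have on a closed Riemannian manifold $(M^n,g)$. When $3\le n\le 7$, the min-max theory of Almgren \cite{Alm}, Pitts \cite{Pit} and Schoen--Simon \cite{SS} provides one closed minimal hypersurface. Yau asked for much more.

\begin{conjecture}[Yau \cite{Yau}]\label{conj:yau}
A closed Riemannian $3$-manifold admits infinitely many closed immersed minimal surfaces.
\end{conjecture}

This is now known for embedded hypersurfaces when $3\le n\le7$. It was proved for positive Ricci curvature by Marques--Neves \cite{MN}, for generic metrics by Irie--Marques--Neves \cite{IMN}, and for all metrics by Song \cite{Song}. For generic metrics the hypersurfaces are dense \cite{IMN} and equidistributed \cite{MNS}. Wang \cite{Wang} conjectured that infinitely many of them lie in each mod $2$ homology class. He proved this for generic metrics through an equivariant form of Zhou's multiplicity one theorem \cite{Zhou}. See Li--Wang \cite{LW} for results without genericity.

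We study these questions for surfaces in manifolds of higher dimension, where they take the following form.

\begin{conjecture}\label{conj:main}
If $n\ge4$, every two-dimensional homology class of a closed Riemannian $n$-manifold contains infinitely many closed immersed minimal surfaces.
\end{conjecture}

Variational methods give much less here. Branched minimal surfaces are produced by harmonic map theory under topological hypotheses \cite{SU,SY}, by minimization in a nonzero integral class \cite{Chang}, and by the viscosity method \cite{Riv,PR}. The volume spectrum satisfies a Weyl law in every codimension \cite{LMN,GL,Sta,Weyl}, but for surfaces of higher codimension it is only known to be realized by stationary integral varifolds (see \cite{GT}). For a general metric these methods exclude neither singular points nor repetitions of the same surfaces with multiplicity. To our knowledge, even the existence of one closed minimal surface without branch points has not appeared in the literature for general $M$.

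\subsection{Main results}
Throughout, $(M^n,g)$ is smooth, closed and connected, with $n\ge4$. Immersions are smooth and unbranched. An immersion is \emph{simple} if it does not factor through a nontrivial covering. Our first result confirms Conjecture \ref{conj:main}.

\begin{theorem}\label{thm:main}
Every class in $H_2(M;\mb Z)$ or $H_2(M;\mb Z_2)$ is represented by a sequence of closed, connected, simple, immersed minimal surfaces $S_k$ with distinct images. Moreover, every nonempty open subset of the Grassmann bundle $G_2(M)$ contains a tangent plane of $S_k$ for all large $k$.
\end{theorem}

Together with \cite{Song}, this shows that the statement of Conjecture \ref{conj:yau} holds in every ambient dimension $n\geq3$. The second result is an analogue of \cite{MNS} that needs no genericity and also controls the tangent planes.

\begin{theorem}\label{thm:equi}
There are closed immersed minimal surfaces $S_k$ in $M$, possibly disconnected, such that for every $f\in C^0(G_2(M))$,
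\[
\lim_{k\to\infty}\frac1{\Area(S_k)}\int_{S_k}f(T_xS_k)=\frac1{\operatorname{Vol}(G_2(M))}\int_{G_2(M)}f .
\]
\end{theorem}

Both come from a construction that approximates an arbitrary surface.

\begin{theorem}\label{thm:approx}
Let $\Sigma_0$ be a closed connected immersed surface in $M$ and let $\eta>0$. There is a closed connected immersed minimal surface $S$ such that:
\begin{itemize}
\item[(i)] $S$ contains a normal graph of $C^1$ norm less than $\eta$ over the complement in $\Sigma_0$ of finitely many disjoint discs of total area less than $\eta$;
\item[(ii)] $S$ is homologous to $\Sigma_0$ mod $2$, and if $\Sigma_0$ is oriented, then $S$ is oriented and homologous to $\Sigma_0$ over $\mb Z$;
\item[(iii)] $S$ is simple, provided the tangent plane map $\Sigma_0\to G_2(M)$ is injective.
\end{itemize}
\end{theorem}

\begin{remark}
We do not claim that the surfaces are embedded, and we do not control their genus. The results do not address Wang's conjecture on embedded hypersurfaces.
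\end{remark}

\subsection{Networks of spheres and necks}
We take $\Sigma_0$ together with a very large random collection of small spheres, and call all of these \emph{sheets}. The sheets are far from minimal, but the spheres are stationary on average. At many points where transverse sheets almost meet, we remove discs of radius $\delta$ and insert a small minimal \emph{connector}. It has two ends if $n\ge5$ and three ends if $n=4$. A connector pulls on its sheets like a spring of stiffness about $1/\log(1/\delta)$. We show that the springs can cancel the mean curvature of all the sheets exactly.

Several ingredients have a history. Necks are modelled by logarithmic sources in the doubling constructions of Kapouleas \cite{Kap}; see also Traizet \cite{Tra}. The matching of local solutions along circles follows Mazzeo--Pacard \cite{MP}. That many small holes produce a zeroth order term is familiar from homogenization \cite{CM}. The idea of assembling a closed surface from a large equidistributed supply of pieces is borrowed from Kahn--Markovic \cite{KM}. In contrast with doubling, we need no minimal surface to start from.

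\subsection{The linear theory}
The main difficulty is a supremum estimate for the linearized system as the number of sheets tends to infinity. There is no maximum principle, and moving all sheets by one ambient vector field hardly stretches the springs. We first show that a displacement of small energy is close in mean square to an ambient vector field. That field is controlled by the second variation of the average of the spheres, which we arrange to be nondegenerate modulo Killing fields. Expansion of the random network then turns the mean square bound into a pointwise one.

\subsection{Outline}
Section \ref{sec:prelim} contains notations, a rigidity lemma and the choice of the spheres. The network is built in Section \ref{sec:net}, and the linear estimate is proved in Section \ref{sec:lin}. In Section \ref{sec:glue} we solve the nonlinear problem and prove the theorems. The connectors are constructed in Appendix \ref{app}.

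\section{Preliminary}\label{sec:prelim}

\subsection{Notations for normal graphs}
Let $\mb G$ be the Grassmannian of oriented $2$-planes in $\mb R^n$ with its invariant probability measure, and let $\mb G(M)$ be the associated bundle. We write $\pi_P$ and $\pi_P^\perp$ for the projections onto $P$ and $P^\perp$, and $v^\perp$ when the plane is understood. The space of Killing fields of $M$ is $\mk k$.

For a normal section $u$ of a closed immersed surface $\Sigma$, let $X_u=\exp(u)$ be its graph. Let $\mc E(u)$ be the $L^2(\Sigma)$-gradient of $\Area(X_u)$, so that $X_u$ is minimal exactly where $\mc E(u)=0$. The operator $\mc E$ is quasilinear, with principal part at $u=0$ the normal Laplacian $-\Delta$. For a vector field $\phi$ on $M$, let $\Pi_u\phi$ be the normal section for which $\partial_t|_0X_{u+t\Pi_u\phi}-\phi\circ X_u$ is tangent to $X_u$. It is a smooth matrix function of $(u,\nabla u)$ applied to $\phi\circ X_u$, and $\Pi_0\phi=\phi^\perp$. The first variation of the graph is
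\[
\mc V(u;\phi):=\int_{X_u}\dv_{X_u}\phi=\int_\Sigma\mc E(u)\cdot\Pi_u\phi .
\]
By the second expression, its derivative at $u=0$ is $\int_\Sigma u\cdot\ms J\phi$, where
\[
\ms J\phi=-\Delta\phi^\perp+\ms D\phi
\]
and $\ms D\phi$ is linear in the values of $\phi$ and $\nabla\phi$ along $\Sigma$. By the first expression,
\begin{equation}\label{eq:taylor}
\Big|\mc V(u;\phi)-\mc V(0;\phi)-\int_\Sigma u\cdot\ms J\phi\Big|\le C\int_\Sigma\Big(|\nabla u|^2\|\phi\|_{C^1}+|u||\nabla u|\|\phi\|_{C^2}+|u|^2\|\phi\|_{C^3}\Big)
\end{equation}
for $C^1$-small $u$. The norms of $\phi$ are taken on the ball of radius $|u|$ about the point of integration.

\subsection{Forces and gaps}\label{sub:gap}
Set $r=2$ if $n\ge5$ and $r=3$ if $n=4$. Let $\mathbf P=(P_1,\dots,P_r)\in\mb G^r$ be \emph{transverse}, meaning that $P_i\cap P_j=0$ for $i\ne j$. The map $v\mapsto(\pi_{P_i}^\perp v)_i$ embeds $\mb R^n$ in $\bigoplus P_i^\perp$. The orthogonal complement of its image is the space of \emph{forces}
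\[
\mc F(\mathbf P)=\Big\{c\in\textstyle\bigoplus P_i^\perp:\sum c_i=0\Big\}.
\]
It has dimension $r(n-2)-n>0$, and a nonzero force has all $c_i\ne0$. The \emph{gap} $d_{\mathbf P}(a)$ of $a\in\bigoplus P_i^\perp$ is its orthogonal projection to $\mc F(\mathbf P)$. It vanishes exactly when the affine planes $a_i+P_i$ have a common point.

Put $\alpha_i=e_i-\sqrt{-1}\,e_i'$, where $(e_i,e_i')$ is an oriented orthonormal basis of $P_i$, and extend the inner product complex bilinearly. If $n\ge5$, fix a transverse pair with $\alpha_1\cdot\alpha_2\ne0$. If $n=4$, fix three distinct complex lines in $\mb C^2$. Let $\mk A_0\Subset\mk A\Subset\mk A_1$ be small open $O(n)$-invariant neighborhoods of the orbit of this tuple, chosen so that Lemma \ref{lem:model} holds.

\begin{lemma}\label{lem:rigid}
Given $C_0$, there are $C$ and a finite partition $\mc O$ of $\mb G$ into sets of positive measure with the following property. Let $I_1,I_2$ be finite sets whose elements $s$ carry planes $P_s$. Suppose that for each $O\in\mc O$, the proportion of each $I_k$ with $P_s\in O$ lies between $|O|/C_0$ and $C_0|O|$. Call $e\in I_1\times I_2^{r-1}$ admissible if its tuple of planes lies in $\mk A$, and write $d_e$ for its gap map.
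\begin{itemize}
\item[(i)] For each $s\in I_1$, at least $|I_2|^{r-1}/C$ admissible tuples start with $s$. For $a\in P_s^\perp$, the average of $|d_e(a,0,\dots,0)|^2$ over them is at least $|a|^2/C$.
\item[(ii)] Given $a_s\in P_s^\perp$ for all $s$, there is $v\in\mb R^n$ with
\[
|v|^2\le C\avg_{s\in I_2}|a_s|^2,\qquad \avg_{s\in I_2}|a_s-v^\perp|^2\le C\avg_{e\ \mathrm{admissible}}|d_e(a)|^2 .
\]
\end{itemize}
\end{lemma}

\begin{proof}
On $r$-tuples of $L^2$ maps $a_i(P,t)\in P^\perp$ defined on $\mb G\times[0,1]$, consider
\[
\mc B(a)=\int_{\mk A_0\times[0,1]^r}\big|d_{\mathbf P}\big(a_1(P_1,t_1),\dots,a_r(P_r,t_r)\big)\big|^2 .
\]
The stabilizer of $P$ acts irreducibly on $P^\perp$, so the diagonal terms are $\lambda_i\|a_i\|^2$ with constants $\lambda_i>0$. The other terms are given by integral operators with bounded kernels independent of the $t_i$. Hence the null space of $\mc B$ is finite-dimensional, its elements do not depend on $t$, and $\mc B$ is coercive on its orthogonal complement.

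The null space is $O(n)$-invariant, so it consists of real analytic sections. For transverse $\mathbf P$, the vanishing of the gap is a rank condition. It is expressed by minors that are analytic on the connected manifold $\mb G^r$. Thus a null element has zero gap at every transverse $\mathbf P$.

If $r=3$, fix transverse $P_1,P_2$ and let $v$ be the common point of $a_1+P_1$ and $a_2+P_2$. Then $a_3\equiv v^\perp$. This determines $v$ independently of $P_1,P_2$, so $a_1\equiv a_2\equiv v^\perp$. If $r=2$, then $w\cdot a_1(P)=w\cdot a_2(P')$ for all $w\neq0$ and $P,P'\subset w^\perp$, because transverse pairs are dense when $n-1\ge4$. This common value is a function of $w$ that is linear on every $P^\perp$. It is therefore linear, and again $a_i\equiv v^\perp$. In both cases
\begin{equation}\label{eq:cont}
\inf_v\sum_i\|a_i-v^\perp\|^2\le C\mc B(a).
\end{equation}

Take $\mc O$ of small mesh $\varrho$. Then (i) follows from $\lambda_1>0$. For (ii) and $k=1,2$, divide each $O\times[0,1]$ into equal parts, one for each $s\in I_k$ with $P_s\in O$. This gives $s$ a weight comparable to $1/|I_k|$. Subtract some $v^\perp$ from $(a_s)$ so that its weighted norm $\|a\|$, with $I_2$ counted $r-1$ times, is minimal. Projecting $a_s$ to $P^\perp$ on its part gives an element whose distance from the null space is at least $(1-C\varrho)\|a\|$. On this element, $\mc B\le C\avg|d_e(a)|^2+C\varrho^2\|a\|^2$. So \eqref{eq:cont} gives the second inequality. Finally take for $v$ the least squares fit on $I_2$. It satisfies the first inequality because $\avg_{I_2}|v^\perp|^2\ge|v|^2/C$.
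\end{proof}

\subsection{A stationary family of spheres}
Consider a stationary $2$-varifold with a smooth positive density $\rho$ on $\mb G(M)$. Its second variation has the form $\int_Mv\cdot\mc Lv$ with $\mc L$ self-adjoint. The operator $\mc L$ is elliptic, because its symbol $\int|\pi_P\xi|^2\pi_P^\perp\rho\,dP$ is positive definite. Its kernel contains $\mk k$.

\begin{proposition}\label{prop:family}
For each $\eta'>0$ there are a closed manifold $\mc X$, a smooth positive probability measure $\nu$ on $\mc X$, and a smooth family of embeddings $X_\xi:S^2\to M$, $\xi\in\mc X$, of diameter less than $\eta'$, such that:
\begin{itemize}
\item[(i)] for each $z\in S^2$, the tangent plane of $X_\xi$ at $z$ defines a surjective submersion $\mc X\to\mb G(M)$;
\item[(ii)] the varifold $V=\int|X_\xi|\,d\nu$ is stationary, and $\ker\mc L=\mk k$;
\item[(iii)] a constant multiple of the density of $V$ is within $\eta'$ of $1$.
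\end{itemize}
\end{proposition}

\begin{proof}
\textbf{Step 1:} \emph{a nondegenerate density.} Consider smooth densities $\rho$ close to $1$, invariant under reversal of orientation, with $\int\rho\,\pi_P\,dP=\frac2nI$ at each point. They are stationary by the divergence theorem. Let $\tau$ be the Lie derivative of $g$ along $v$, and let $\mathring\tau_P$ be the trace-free part of $\tau|_P$. Expand the area element along the flow of $v$ and use that the total volume of $M$ is constant. This gives
\begin{equation}\label{eq:second}
\int_Mv\cdot\mc L_\rho v=\frac1n\int_M\Big(|\tau|^2-\frac12(\tr\tau)^2\Big)-\frac12\int_{\mb G(M)}|\mathring\tau_P|^2\rho .
\end{equation}

Choose $\rho$ with $\dim\ker\mc L_\rho$ minimal, and let $v\in\ker\mc L_\rho$. The derivative of \eqref{eq:second} under every allowed variation of $\rho$ must vanish, since otherwise an eigenvalue would move away from zero. So at each point $|\mathring\tau_P|^2$ is a linear function of $\pi_P$. Take orthonormal eigenvectors $e_1,e_2,e_3$ of $\tau$, with eigenvalues $\tau_i$, and let $P$ be spanned by $\cos\theta\,e_1+\sin\theta\,e_2$ and $e_3$. Then
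\[
|\mathring\tau_P|^2=\tfrac12(\tau_1\cos^2\theta+\tau_2\sin^2\theta-\tau_3)^2 .
\]
A linear function of $\pi_P$ has no $\cos4\theta$ term, so $\tau_1=\tau_2$. Thus $\tau=fg$, and \eqref{eq:second} reads $0=(1-\frac n2)\int f^2$. Hence $\ker\mc L_\rho=\mk k$.

\textbf{Step 2:} \emph{approximation by spheres.} Let $\mc X$ be the orthonormal frame bundle, and give $\nu$ a density proportional to $\rho(x,e_1\wedge e_2)$. For $\xi=(x,e)$, map the ellipsoid $\{z_1^2+z_2^2+a^{-2}z_3^2=1\}$ into $M$ by $z\mapsto\exp_x(t\sum z_ie_i)$. The map in (i) extends smoothly to $t=0$, where it is a bundle projection. So (i) holds for small $t$, and the average of these spheres has a smooth positive density. After normalization this density $\rho'$ tends smoothly to $\rho$ as $t\to0$ and then $a\to0$.

\textbf{Step 3:} \emph{correction.} Let $\mc M(v)$ be the mass of the image of the varifold $\rho'$ under the map $\exp(v)$. By Step 1 and the implicit function theorem, there is a $C^{2,1/2}$-small $v$ at which the $L^2$-gradient of $\mc M$ is a Killing field $K$. Composing $\exp(v)$ with the flow of $K$ preserves $\mc M$, and varies $v$ by a field within $o(1)\|K\|$ of $K$. Hence $K=0$, and $v$ is smooth by elliptic regularity. Compose all the spheres with $\exp(v)$. Their average is now stationary. By semicontinuity its nullity is at most $\dim\mk k$, which proves (ii). Properties (i) and (iii) persist.
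\end{proof}

\begin{lemma}\label{lem:two}
The image of $d\nu\,dz\,dz'$ under $(\xi,z,z')\mapsto(X_\xi(z),X_\xi(z'))=(y,y')$ has density comparable to $\dist(y,y')^{2-n}$ near the diagonal. Given $(y,y')$, the mean of the normal projection of $X_\xi$ at $z$ is at least $C^{-1}\pi^\perp_\omega-o(1)I$ as $y'\to y$. Here $\omega$ is the unit direction from $y$ to $y'$.
\end{lemma}

\begin{proof}
Use polar coordinates for $z'$ about $z$ and for $y'$ about $y$. The map extends smoothly to radius zero, and the two radii are comparable. At radius zero it factors through the bundle of pairs $(P,\omega)$ with $\omega\in P$, onto which it is a submersion by Proposition \ref{prop:family}(i). Both claims follow by integrating over the compact fibers.
\end{proof}

\section{Random networks}\label{sec:net}

Fix $\Sigma_0$ and a family as in Proposition \ref{prop:family}. From now on $\delta$ is sufficiently small. Constants $C$, including those in exponents and those implicit in $\asymp$, do not depend on $\delta$. Put
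\[
\La=\log(1/\delta),\quad \Gamma=\log\La,\quad \ell=\La^{5/2}\Gamma^{1/2}\delta,\quad h=\La^7\delta,\quad R=\La^{12}\delta,
\]
\[
m=\lceil\delta^{-k_0}\rceil,\qquad N=m\delta^{n-2},\qquad N_0=\delta^nN,
\]
where $k_0$ is a large constant. Fix a cover of $M$ by balls of radius $R$ with bounded overlap. The letter $B$ alone denotes a member of this cover.

\subsection{Sites and edges}
Choose $\xi_1,\dots,\xi_m$ independently with law $\nu$. The \emph{sheets} are $\Sigma_0$ and the spheres $\Sigma_j=X_{\xi_j}(S^2)$. Let $\Sigma$ be their disjoint union, $\mu$ its area measure divided by $m$, and $\langle\cdot,\cdot\rangle$ the product of $L^2(\mu)$. In the definitions below we use the induced metric on $\Sigma_0$. On the other sheets we use a fixed round metric on $S^2$ for which every $X_\xi$ increases lengths.
\begin{itemize}
\item \emph{Patches} and \emph{blocks} are the Voronoi regions of fixed maximal $\ell$-separated and $h$-separated sets. Near each of them we trivialize the normal bundle by radial parallel transport. This defines \emph{constant} sections.
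\item Fix a maximal $\La^2\delta$-separated set on each sheet. In the disc of radius $\La^2\delta/3$ about each of its points, choose a uniformly random point. These are the \emph{active sites}.
\item On each $\Sigma_j$ with $j\ge1$, take a Poisson process of intensity $\delta^{-2}$. Its points at distance more than $3\delta$ from all its other points and from all active sites are the \emph{passive sites}.
\item \emph{Cells} are the Voronoi regions $Q\subset M$ of a maximal $\delta^2$-separated set $\{y_Q\}$. Over $Q$ we identify $TM$ with $T_{y_Q}M=\mb R^n$ by radial parallel transport.
\end{itemize}
All random choices are independent. A site $s$ has a tangent plane $P_s\in\mb G$; on a nonorientable $\Sigma_0$ we orient it arbitrarily. A patch has $\asymp\La\Gamma$ active sites and at most $\La^6$ sites. A block has $\asymp\La^{10}$ active sites and at most $C\La^{14}$ sites.

Next, each active site $s$ independently makes a \emph{proposal} $e(s)$. This is a uniformly random admissible tuple consisting of $s$ and $r-1$ passive sites in the same cell. Order the active sites, and discard each proposal that shares a site with an earlier proposal. The remaining proposals are the \emph{edges}. They are pairwise disjoint. For an edge in the cell $Q$ we put $y_e=y_Q$.

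\subsection{Properties of the network}

\begin{proposition}\label{prop:net}
If $k_0$ is large, the following hold with probability tending to $1$ as $\delta\to0$.
\begin{itemize}
\item[(N1)] $|\frac1m\sum_{j\geq1} f(\xi_j)-\int f\,d\nu|\le\delta^{3n}\|f\|_{C^1}$ for all $f\in C^1(\mc X)$.
\item[(N2)] Each cell has $\asymp\La^{-4}N_0$ active sites and $\asymp N_0$ passive sites, and Lemma \ref{lem:rigid} applies to these two sets. Each block outside $\Sigma_0$ has $\asymp\La^{14}$ passive sites.
\item[(N3)] For cells $Q,Q'$, at most $C\delta^nN_0$ patches contain distinct sites $s\in Q$ and $s'\in Q'$. If $h/2\le\dist(y_Q,y_{Q'})\le3h$ and $\omega$ is the direction from $y_Q$ to $y_{Q'}$, then
\[
\sum_{(s,s')}\pi^\perp_{P_s}\ge C^{-1}m\delta^{4n-4}h^{2-n}\big(\pi_\omega^\perp-o(1)I\big).
\]
The sum is over passive sites $s\in Q$, $s'\in Q'$ on a common sheet.
\item[(N4)] Each patch meets at most $C\La\Gamma$ edges. For a constant section $a$ on it, the edges with active site $s$ in the patch satisfy $\sum|d_e(a(s),0,\dots,0)|^2\ge\La|a|^2$.
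\item[(N5)] Let $a$ be equal to a constant section $a_{\ms b}$ on each block $\ms b$, and form its gaps from its values at the sites. Then for each $B$,
\[
\sum_{y_e\in10B}|d_e(a)|^2\ge\sum_{y_Q\in10B}\ \sum_{s\in Q\ \mathrm{active}}\mb E|d_{e(s)}(a)|^2-C\La^6\sum_{\ms b\cap11B\ne\emptyset}|a_{\ms b}|^2 ,
\]
where $\mb E$ is the mean over the possible proposals of $s$.
\item[(N6)] If $S$ is a set of at most $\La^{-40n}N$ patches that all meet one ball $10B$, then at most $18|S|$ edges have two or more sites in $S$.
\end{itemize}
\end{proposition}

\begin{proof}
Besides the Chernoff--Hoeffding bounds we use two standard inequalities. First, for an adapted sequence of events and $t\ge\sigma$,
\begin{equation}\label{eq:freed}
\mb P\big(\text{at least $t$ occur, and their conditional probabilities sum to at most $\sigma$}\big)\le(\mathrm e\sigma/t)^t;
\end{equation}
see \cite{Fre}. Second, let $Y_i$ be independent positive semidefinite $k\times k$ matrices with $\|Y_i\|\le C$ and $\|\sum\mb EY_i\|\le\sigma$. The matrix Bernstein inequality \cite{Tro} gives
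\begin{equation}\label{eq:bern}
\mb P\Big(\Big\|\sum(Y_i-\mb EY_i)\Big\|\ge t\Big)\le2k\exp\Big(-\frac{t^2}{C'(\sigma+t)}\Big).
\end{equation}
The numbers of cells, patches and blocks are polynomial in $1/\delta$.

\emph{(N1)--(N3).} For (N1) it suffices to count the $\xi_j$ in each part of a partition of $\mc X$ of mesh $\delta^{3n+1}$. The passive sites have intensity $\asymp\delta^{-2}$. Pairs of sites have intensity at most $C\delta^{-4}$, and pairs of passive sites more than $3\delta$ apart have intensity $\asymp\delta^{-4}$. By Proposition \ref{prop:family}(i) and Lemma \ref{lem:two}, the assertions about cells therefore hold in expectation, with $C_0$ independent of $\mc O$. Each count is a sum over $m$ independent sheets of terms bounded by $C\delta^{-4}$, and $\Sigma_0$ is negligible. Hoeffding's inequality proves these assertions for large $k_0$. Finally, a block contains $\asymp\La^{14}$ disjoint discs of radius $4\delta$ free of active sites. Independently and with probability at least $1/C$, each has exactly one Poisson point, within $\delta$ of its center. This gives the assertion about blocks.

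\emph{(N4).} Fix the sites. A proposal contains a given passive site with probability at most $C/N_0$, and two given passive sites with probability at most $C/N_0^2$. By \eqref{eq:freed}, we may assume that each patch meets at most $C\La\Gamma$ proposals and each block at most $C\La^{10}$. By Lemma \ref{lem:rigid}(i) and \eqref{eq:bern}, the sum in (N4) taken over proposals is at least $C^{-1}\La\Gamma|a|^2$, except with probability $C\mathrm e^{-\La\Gamma/C}$. Given the earlier proposals, each proposal is discarded with probability at most $C\La^{-4}$. By \eqref{eq:freed}, we may assume that at most $\La$ of those made in any one patch are discarded. This proves (N4).

\emph{(N5).} Apply \eqref{eq:bern} to the quadratic forms $|d_{e(s)}(a)|^2$ in the variables $a_{\ms b}$, with $\sigma=C\La^{10}$ and $t=\La^6$. This proves (N5) with proposals in place of edges. It remains to show that each block meets at most $C\La^6$ discarded proposals. Given the past, a proposal is discarded and contains a given passive site $s$ with probability at most
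\[
CN_0^{-1}\big(\mathbf 1_{\{s\text{ already proposed}\}}+\La^{-4}\big).
\]
Sum over the $C\La^{-4}N_0$ active sites in the cell of $s$, and then over the passive sites of the block. The total is at most $C\La^6$. The active sites of the block contribute at most $C\La^6$ as well. Now use \eqref{eq:freed}.

\emph{(N6).} Let $k=|S|$ and $\varsigma=k/N\le\La^{-40n}$. Let $n_Q$ be the number of sites of $S$ in $Q$, and call $Q$ \emph{heavy} if $n_Q\ge\varsigma^{1/4}N_0$. There are at most $\La^6\varsigma^{3/4}\delta^{-n}$ heavy cells. By (N3), at most $C\La^{12}\varsigma^{1/2}k\le\La^{-6}k$ patches have two sites in heavy cells. So at most $2k$ sites of $S$ lie in heavy cells, and they belong to at most $2k$ edges.

In the other cells, the expected number of proposals with two sites in $S$ is at most $C\sum n_Q^2/N_0\le C\La^6\varsigma^{1/4}k$. By \eqref{eq:freed}, there are $16k$ or more with probability at most $(C\La^{96}\varsigma^4)^k$. By (N1), at most $\La^{12n}N$ patches meet $10B$, so there are at most $(\mathrm e\La^{12n}/\varsigma)^k$ choices of $S$. The total probability of failure is at most
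\[
CR^{-n}\sum_{1\le k\le\La^{-40n}N}(k/N)^k\le CR^{-n}/N\to0.\qedhere
\]
\end{proof}

We fix a network with these properties. Note that (N1) gives $\mu(B(y,t))\le Ct^n$ for $t\ge\delta$.

\section{Linear theory}\label{sec:lin}

\subsection{The operator and the main estimate}
Let $\|\cdot\|_{k,\delta}$ be the $C^{k,1/2}$ norm in which a derivative or seminorm of order $j$ carries the factor $\delta^j$. For functions on $\Sigma$ and vector fields on $M$, respectively, set
\[
\|u\|_R^2=\sup_{y\in M}R^{-n}\int_{B(y,R)}|u|^2d\mu,\qquad [\phi]_j=\int_M\|\phi\|_{C^j(B(y,2\delta))}\,dy .
\]
For functions on $M$ we define $\|\cdot\|_R$ using the volume measure. Multiplying the radii by a constant gives equivalent norms.

For a site $s$, let $D_s$ be the disc of radius $\delta$ about $s$ in the induced metric, with normal coordinates $x\in P_s$ and the radially parallel normal frame. These discs are disjoint. Fix a smooth radial $\chi$ with $\chi=0$ for $|x|\le\frac14$ and $\chi=1$ for $|x|\ge\frac12$. The function $\psi=\frac1{2\pi}\Delta(\chi\log|x|)$ is radial and has integral $1$. Define $\psi_s$ by $\psi_s\,dA=\delta^{-2}\psi(x/\delta)\,dx$, and for a normal section $u$ put
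\[
u_s=\int_{D_s}\psi_su\in P_s^\perp,\qquad d_e(u)=d_e\big((u_s)_{s\in e}\big).
\]
Since $\psi$ is radial and the sites of $e$ lie within $\delta^2$ of $y_e$,
\begin{equation}\label{eq:gapphi}
|d_e(\phi^\perp)|\le C\delta^2\|\phi\|_{C^2(B(y_e,2\delta))}.
\end{equation}
For each edge, let $\kappa_e$ be any endomorphism of its force space $\mc F_e$ with
\begin{equation}\label{eq:kappa}
\big\|\tfrac{\La}{2\pi}\kappa_e-I\big\|\le\tfrac12 .
\end{equation}
All estimates are uniform in this choice. The operator of the spring system is
\[
Au=-\Delta u+\sum_e\sum_{s\in e}\psi_s\big(\kappa_ed_e(u)\big)_s .
\]

We add two lower order terms. Take a partition of unity $\{\chi_a\}$ on $M$ subordinate to balls of radius $\delta$, with bounded overlap and $|\nabla^j\chi_a|\le C_j\delta^{-j}$, such that each $\chi_a\ge1/C$ on a ball of radius $\delta/C$. Given a normal section $\zeta$, let $\phi_a$ minimize $\int\chi_a|\zeta-\phi_a^\perp|^2d\mu$ among vector fields that are affine in normal coordinates on the $a$-th ball. By (N1), these least squares problems are uniformly nondegenerate after rescaling. Put $\mc P\zeta=\sum\chi_a\phi_a$. For a linear functional $\ms l$ on vector fields, define the section $\mc P^*\ms l$ by $\langle\mc P^*\ms l,\zeta\rangle=\ms l(\mc P\zeta)$. Each fit is bounded and reproduces affine fields, so
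\begin{gather}
[\mc P\phi^\perp-\phi]_0+\delta[\mc P\phi^\perp-\phi]_1\le C\delta^2[\phi]_2,\label{eq:P1}\\
\|\mc P^*\ms l\|_{0,\delta}\le C\quad\text{if }|\ms l(\phi)|\le[\phi]_0+\delta[\phi]_1\text{ for all }\phi.\label{eq:P2}
\end{gather}
With a fixed basis $\{K_j\}$ of $\mk k$, define
\[
\ms Ku=\sum_j\langle u,K_j^\perp\rangle K_j^\perp,\qquad \hat Au=Au+\mc P^*\langle u,\ms D\,\cdot\rangle+\ms Ku .
\]

\begin{theorem}\label{thm:lin}
Let $0<\eps<\frac14$ and let $\delta$ be small. Then $\hat A:C^{2,1/2}\to C^{0,1/2}$ is invertible. Suppose that $\hat Au=f$, where
\begin{equation}\label{eq:hyp}
\delta^2\|f\|_{0,\delta}\le F_2,\qquad|\langle f,\phi^\perp\rangle|\le F_1[\phi]_1+F_2\big([\phi]_2+\delta[\phi]_3\big)\quad\text{for all }\phi .
\end{equation}
Then
\[
\sup|u|\le\delta^{-\eps}(F_1+F_2),\qquad \delta\|\nabla u\|_{1,\delta}+\max_e|d_e(u)|\le\delta^{-\eps}(\delta F_1+F_2).
\]
\end{theorem}

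In the next two lemmas $U=\sup|u|$, and $E$ is a number such that
\begin{equation}\label{eq:E}
|Au|\le C\delta^{-2}E,\qquad\delta^{1/2}U\le E .
\end{equation}

\subsection{From mean square bounds to pointwise bounds}

\begin{lemma}\label{lem:sup}
For each $\eps>0$ and small $\delta$, we have $U\le\delta^{-\eps}(\|u\|_R+E)$.
\end{lemma}

\begin{proof}
\textbf{Step 1:} \emph{an estimate on one sheet.} Here sums over $s$ run over sites that belong to edges. For $s\in e$, let $\kappa^s$ be the diagonal block of $\kappa_ed_e$ at $s$. On one sheet,
\begin{equation}\label{eq:sheet}
-\Delta u+\sum_s\psi_s\kappa^su_s=Au+\sum_s\psi_sg_s,\qquad |g_s|\le\frac C\La\sum_{s'\in e\setminus\{s\}}|u_{s'}| .
\end{equation}
Let $\mc Q(w)=\int|\nabla w|^2+\sum\kappa^sw_s\cdot w_s$. Every term is nonnegative by \eqref{eq:kappa}. On a disc of radius $C\ell$ about a patch, $\psi_s$ minus the uniform probability density has $H^{-1}$ norm at most $C\Gamma^{1/2}$. So $w_s$ differs from the mean of $w$ by at most $C\Gamma^{1/2}$ times the $L^2$ norm of its gradient on that disc. Combine this with (N4) and sum over patches. The connection forms are $O(\ell)$ and can be absorbed, so
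\begin{equation}\label{eq:coer}
\ell^{-2}\int|w|^2+\max_s|w_s|^2\le C\Gamma^2\mc Q(w).
\end{equation}

For a patch $p$, choose $\varphi_p\asymp\exp(-\dist(\cdot,p)/(\Gamma^4\ell))$ on its sheet, constant on each $D_s$, with $|\nabla\log\varphi_p|\le C/(\Gamma^4\ell)$. Test \eqref{eq:sheet} with $\varphi_p^2u$ and absorb $\int|\nabla\varphi_p|^2|u|^2$ using \eqref{eq:coer}. This gives
\begin{equation}\label{eq:agmon}
\mc Q(\varphi_pu)^{1/2}\le C\Gamma\sum_s\varphi_p(s)|g_s|+\La^CE .
\end{equation}
Let $U_p$ be the supremum of $|u|$ on the $\delta$-neighborhood of $p$, so that $|u_s|\le CU_p$ for $s\in p$. On a disc $D$ of radius $C\ell$ about $p$, Kato's inequality and the logarithmic bound for the Green function give
\begin{equation}\label{eq:local}
U_p\le C\ell^{-1}\|u\|_{L^2(D)}+C\Gamma\sum_{D_s\cap D\neq\emptyset}\big(|g_s|+\La^{-1}|u_s|\big)+\La^CE .
\end{equation}
By \eqref{eq:coer}, \eqref{eq:agmon} and (N4), we conclude that $U_p\le\Gamma^C\sum_s\varphi_p(s)|g_s|+\La^CE$.

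\textbf{Step 2:} \emph{localization.} Suppose that $|u|$ is maximal at a point over $y_0\in B$. Let $\mc I$ be the set of patches meeting $2B$, and put $W_p=U_p\exp(-\dist_M(p,y_0)/(\La\ell))$. Outside $\mc I$ we have $W_p\le\delta U$. Step 1 therefore gives
\begin{equation}\label{eq:kernel}
W_p\le\sum_{q\in\mc I}\ms k(p,q)W_q+\La^CE,\qquad \ms k(p,q)=\frac{\Gamma^C}\La\sum_{(s,s')}\varphi_p(s)^{1/2}.
\end{equation}
The last sum is over distinct sites $s,s'$ of a common edge, with $s$ on the sheet of $p$ and $s'\in q$. By (N4), the row and column sums of $\ms k$ are at most $\Gamma^C$. Summing \eqref{eq:local} also gives
\begin{equation}\label{eq:sum}
\sum_{p\in\mc I}W_p\le\La^CN(\|u\|_R+E).
\end{equation}

\textbf{Step 3:} \emph{expansion.} Fix $\beta\in(0,\frac12)$ with $N^\beta\le\delta^{-\eps/2}$. Let $\ms W$ be the maximum of $|S|^{\beta-1}\sum_{p\in S}W_p$ over nonempty $S\subset\mc I$. Let $S$ attain it, and put $k=|S|$. Since $U\le\ms W$, the lemma follows from \eqref{eq:sum} if $k\ge\La^{-40n-1}N$.

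Otherwise put $\omega(q)=\sum_{p\in S}\ms k(p,q)$. Then $\omega\le\Gamma^C$ and $\sum\omega\le\Gamma^Ck$. By the definition of $\ms W$, the set
\[
S'=\{q\in\mc I:W_q>\ms W(\La^{1/2}k)^{-\beta}\}
\]
has at most $\La^{1/2}k$ elements. Let $S^+$ consist of the patches within intrinsic distance $\La^{1/4}\ell$ of $S$, so that $|S^+|\le C\La^{1/2}k$. Apply (N6) to $S^+\cup S'$, and use the decay of $\varphi_p$ for sites outside $S^+$. We obtain $\sum_{S'}\omega\le\Gamma^C\La^{-1/2}k$. By Jensen's inequality,
\[
\sum_{S'}\omega W\le\ms W\int_0^{\Gamma^C}\big|S'\cap\{\omega>t\}\big|^{1-\beta}dt\le\Gamma^C\ms W(\La^{-1/2}k)^{1-\beta}.
\]
Outside $S'$ we use the pointwise bound on $W_q$. Summing \eqref{eq:kernel} over $S$ now gives
\[
k^{1-\beta}\ms W\le\Gamma^C\big(\La^{-(1-\beta)/2}+\La^{-\beta/2}\big)k^{1-\beta}\ms W+k\La^CE .
\]
The first term on the right is absorbed, and $\ms W\le N^\beta\La^CE$.
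\end{proof}

\subsection{Approximation by an ambient vector field}
Let $\mathbf d$ be the function on $\Sigma$ equal to $|d_e(u)|$ on $D_s$ for $s\in e$, and to zero elsewhere. Write $E'=\La^{-2}\|u\|_R+\La^CE$, with a sufficiently large exponent $C$.

\begin{lemma}\label{lem:korn}
We have $\|\mathbf d\|_R\le CE'$. Moreover, there is a smooth vector field $v$ on $M$ with
\[
\|u-v^\perp\|_R\le CE',\qquad h^j\|\nabla^jv\|_R\le C_j\|u\|_R,\qquad h^j|\nabla^jv|\le C_jU .
\]
\end{lemma}

\begin{proof}
\textbf{Step 1:} \emph{energy.} Test $Au$ with $\theta^2u$, where $\theta$ is a cutoff on $M$ at scale $R$. The gap $d_e(\theta^2u)$ differs from $\theta(y_e)^2d_e(u)$ by at most $C(\theta(y_e)\delta/R+\delta^2/R^2)$ times the mean of $|u|$ over the discs of $e$. So \eqref{eq:kappa} and the Cauchy--Schwarz inequality give
\begin{equation}\label{eq:cacc}
\delta\|\nabla u\|_R+\La^{-1/2}\|\mathbf d\|_R\le C\La^{-12}\|u\|_R+\La^CE .
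\end{equation}
In particular $\La^2(h\|\nabla u\|_R+\|\mathbf d\|_R)\le CE'$. Below, changes of frame at distance $Ch$ cause errors $O(hU)$. These errors and the contribution of $\Sigma_0$ to $\|u-v^\perp\|_R$ are covered by \eqref{eq:E}.

\textbf{Step 2:} \emph{one vector for each cell.} On each block let $a$ be the constant section given by the mean of $u$. By the Poincar\'e inequality and \eqref{eq:cacc},
\[
\|u-a\|_R\le CE',\qquad\frac{\La^4\delta^2}m\sum_{y_e\in10B}|d_e(a)|^2\le CR^nE'^2 .
\]
Multiply (N5) by $\La^4\delta^2/m$. Its error term becomes at most $C\La^{-4}R^n\|u\|_R^2$. Thus Lemma \ref{lem:rigid}(ii) and (N2) give vectors $v_Q$ with
\begin{equation}\label{eq:cell}
\frac{\delta^2}m\sum_{y_Q\in10B}\ \sum_{s\in Q\ \mathrm{passive}}|a(s)-v_Q^\perp|^2\le CR^nE'^2
\end{equation}
for every $B$. The field $v_0$ equal to $v_Q$ on $Q$ satisfies $|v_0|\le CU$ and $\|v_0\|_R\le C\|u\|_R$.

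\textbf{Step 3:} \emph{comparison of cells.} For a pair $(s,s')$ in the sum of (N3),
\[
|\pi_{P_s}^\perp(v_Q-v_{Q'})|^2\le C\Big(|a(s)-v_Q^\perp|^2+|a(s')-v_{Q'}^\perp|^2+\int_{D(s,Ch)}|\nabla u|^2+h^2U^2\Big),
\]
where $D(s,Ch)$ is an intrinsic disc. Each site lies in at most $C(h/\delta)^2$ such pairs. Work in normal coordinates on $10B$. Let $w=\theta v_0$, where $\theta$ is a cutoff equal to $1$ on $5B$ and supported in $6B$, and write $\Delta_xw=w(\cdot+x)-w$. Summing over the pairs and using (N3), \eqref{eq:cacc} and \eqref{eq:cell}, we get
\[
h^{-n}\int_{h\le|x|\le2h}\Big(\|\pi_x^\perp\Delta_xw\|_{L^2}^2-o(1)\|\Delta_xw\|_{L^2}^2\Big)dx\le CR^nE'^2 .
\]
Here the cutoff costs at most $C(h/R)^2R^n\|v_0\|_R^2$. Now
\[
\int_{1\le|x|\le2}(1-\cos x\cdot\xi)\,\pi_x^\perp\,dx\ge C^{-1}\min(1,|\xi|^2)\,I .
\]
Indeed, the left side is positive definite for $\xi\ne0$, and so are its limit at infinity and its quadratic term at $0$. By Plancherel's theorem, $\|\Delta_xw\|_{L^2}^2\le CR^nE'^2$ whenever $|x|\le Ch$.

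Let $v$ be a mollification of $v_0$ at scale $h$. It has the stated derivative bounds. Both $v-v_0$ and the oscillation of $v$ on balls of radius $Ch$ have norm $\|\cdot\|_R$ at most $CE'$. By (N2), \eqref{eq:cell} therefore holds with $v(s)$ in place of $v_Q$. On each block outside $\Sigma_0$, the section $a-v^\perp$ is constant up to this oscillation, and there are $\asymp(h/\delta)^2$ passive sites. Hence $\|a-v^\perp\|_R\le CE'$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:lin}}
Let $\hat{\ms J}\phi=\ms J\phi+\ms K\phi^\perp$. By \eqref{eq:P1}, for every section $u$,
\begin{equation}\label{eq:macro}
\langle\hat Au,\phi^\perp\rangle=\langle u,\hat{\ms J}\phi\rangle+\frac1m\sum_e\kappa_ed_e(u)\cdot d_e(\phi^\perp)+O\big(\delta\sup|u|\,[\phi]_2\big).
\end{equation}
Define $\hat{\mc L}$ by
\[
\int_Mv\cdot\hat{\mc L}\phi=\int_Mv\cdot\mc L\phi+\sum_j\int v^\perp\!\cdot K_j\,dV\int\phi^\perp\!\cdot K_j\,dV .
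\]
It is self-adjoint and elliptic, and it is invertible because $\ker\mc L=\mk k$. Since $V$ is stationary, $\int v\cdot\mc L\phi$ is the $\nu$-average of $\int_{X_\xi}v^\perp\cdot\ms J\phi$. So (N1) gives
\begin{equation}\label{eq:mean}
\langle v^\perp,\hat{\ms J}\phi\rangle=\int_Mv\cdot\hat{\mc L}\phi+O\big(\delta^{2n}\|v\|_{C^1}[\phi]_3\big).
\end{equation}

\emph{The case $F_1=0$.} By \eqref{eq:P2}, condition \eqref{eq:E} holds with $E=F_2+\delta^{1/2}U$. Take $v$ from Lemma \ref{lem:korn}. Let $\theta$ be a cutoff equal to $1$ on $B$ and supported in $2B$, and solve $\hat{\mc L}\phi=\theta^2v$. Put
\[
\Phi(y)=\|\phi\|_{C^2(B(y,5\delta))}+\delta\|\phi\|_{C^3(B(y,5\delta))}.
\]
Summing over the balls $B'$ of the cover, we claim that
\begin{equation}\label{eq:green}
\sum_{B'}R^{n/2}\|\Phi\|_{L^2(B')}\le C\La R^n\|u\|_R .
\end{equation}
For $B'$ near $B$, use $L^2$ elliptic estimates, the bounds on $\nabla^jv$, and the Sobolev inequality on balls of radius $C\delta$. For the other balls, use that $\hat{\mc L}^{-1}$ is a pseudodifferential operator of order $-2$. This gives $\Phi(y)\le C\dist(y,B)^{-n}R^n\|u\|_R$, and the sum produces the factor $\La$.

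Now combine \eqref{eq:mean}, \eqref{eq:macro}, \eqref{eq:hyp}, \eqref{eq:gapphi} and \eqref{eq:green}, applying the Cauchy--Schwarz inequality on each $B'$:
\[
\int\theta^2|v|^2\le C\big(\|u-v^\perp\|_R+\|\mathbf d\|_R+E\big)\La R^n\|u\|_R\le C\La R^nE'\|u\|_R .
\]
Since $\|u\|_R\le C(\|v\|_R+E')$, we get $\|u\|_R\le C\La E'$, and hence $\|u\|_R\le\La^CE$. Lemma \ref{lem:sup} then gives $U\le\delta^{-\eps/4}(F_2+\delta^{1/2}U)$, so $U\le2\delta^{-\eps/4}F_2$. By Schauder estimates at scale $\delta$,
\begin{equation}\label{eq:F2}
\|u\|_{2,\delta}\le C\delta^{-\eps/4}F_2 .
\end{equation}
In particular $\hat A$ is injective. It is a finite rank perturbation of $-\Delta$, so it is invertible.

\emph{The general case.} By the Hahn--Banach theorem, $\langle f,\phi^\perp\rangle=\ms l_1(\phi)+\ms l_2(\phi)$, where $\ms l_i$ is bounded by the term containing $F_i$ in \eqref{eq:hyp}. Define $\mc S\phi$ in the same way as $\mc P$, but by fitting $\phi$ itself in $L^2(\chi_a\,d\mathrm{vol})$. Then
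\[
[\mc S\phi]_1\le C\|\phi\|_{W^{1,1}},\qquad[\mc S\phi-\phi]_1\le C\delta[\phi]_2 .
\]
So $\ms l_1\circ\mc S$ is integration against a field $\gamma$ with $\|\gamma\|_{W^{-1,p}}\le CF_1$ and $\|\gamma\|_{C^j}\le C_j\delta^{-1-j}F_1$. Take $p=4n/\eps$ and $v=\hat{\mc L}^{-1}\gamma$. The $L^p$ estimates and interpolation give
\[
\|v\|_{C^{1+j}}\le C_j\delta^{-j-\eps/4}F_1 .
\]
By \eqref{eq:gapphi}, \eqref{eq:P2}, \eqref{eq:macro} and \eqref{eq:mean}, the section $f-\hat Av^\perp$ satisfies \eqref{eq:hyp} with $(F_1,F_2)$ replaced by $(0,C(F_2+\delta^{1-\eps/4}F_1))$. Apply \eqref{eq:F2} to $u-v^\perp$ and add the bounds for $v^\perp$. \qed

\section{Gluing and proofs of the main results}\label{sec:glue}

\subsection{Connectors}
Fix $\eps=1/20$. For a section $u$ on $D_s$, let $u^\circ$ be its restriction to $\partial D_s$ minus its mean there. For an edge $e$, let $\mc Z_e$ be the set of triples $(b,c,\vartheta)$, where $b\in\mb R^n$, $c\in\mc F_e$, and $\vartheta=(\vartheta_s)_{s\in e}$ consists of sections of mean zero on the circles $\partial D_s$, subject to
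\[
|b|\le\delta^{2-3\eps},\qquad|c|\le\delta^{2-\eps},\qquad\|\vartheta_s\|_{2,\delta}\le\delta^{2-\eps}.
\]
The next proposition is proved in Appendix \ref{app}. In it $T_e$ is the connector, and the sections $w^s$ cap off its ends by discs.

\begin{proposition}\label{prop:conn}
To each $(b,c,\vartheta)\in\mc Z_e$ one can assign a compact oriented immersed minimal surface $T_e\subset B(y_e,2\delta)$ of area at most $C\delta^2$, and sections $w^s$ on $D_s$ for $s\in e$, with the following properties.
\begin{itemize}
\item[(i)] A collar of $\partial T_e$ consists of the oriented graphs of the $w^s$ over $\{\delta/2\le|x|\le\delta\}$. The $w^s$ depend continuously on $(b,c,\vartheta)$ in the $C^{2,1/4}$ topologies.
\item[(ii)] $|w^s|\le C\delta^{2-3\eps}$, $\ \|\nabla w^s\|_{1,\delta}\le C\delta^{1-\eps}$, and $\|\mc E(w^s)+2\pi\psi_sc_s\|_{0,\delta}\le C$.
\item[(iii)] $\|(w^s)^\circ-\vartheta_s\|_{2,\delta}\le C\delta^2$. The tuple $\bar w=(\int\psi_sw^s)_{s\in e}$ satisfies
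\[
|\bar w-b^\perp-\La c|\le\tfrac18\La|c|+C\La\delta^2 .
\]
\item[(iv)] The functional $\mc W_e(\phi)=\sum_{s\in e}\int_{D_s}\mc E(w^s)\cdot\Pi_{w^s}\phi$ vanishes on $\mk k$. With norms taken on $B(y_e,2\delta)$,
\[
\big|\mc W_e(\phi)+2\pi c\cdot d_e(\phi^\perp)\big|\le C\La\delta^{4-2\eps}\|\phi\|_{C^1}+C\delta^4\|\phi\|_{C^2}.
\]
\end{itemize}
\end{proposition}

\subsection{The fixed point problem}
Let $\mc Z$ be the set of $z=(u,(b_e,c_e,\vartheta_e)_e)$ such that $(b_e,c_e,\vartheta_e)\in\mc Z_e$ for all $e$ and
\[
\sup|u|\le\delta^{2-3\eps},\qquad\|\nabla u\|_{1,\delta}\le\delta^{1-\eps}.
\]
It is convex, and compact in the $C^{2,1/4}$ topology.

\begin{theorem}\label{thm:fixed}
For small $\delta$ there is $z\in\mc Z$ such that $u=w^s$ on $D_s$ for every site $s$ of every edge, and $\mc E(u)=0$ outside these discs.
\end{theorem}

\begin{proof}
\textbf{Step 1:} \emph{the error terms.} By Proposition \ref{prop:conn}(i), $\mc E(w^s)$ vanishes near $\partial D_s$, and we extend it by zero. For $z\in\mc Z$ set
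\[
\mc N=\mc E(u)-\sum_s\mc E(w^s),\qquad\mc C(\phi)=\frac1m\Big(\mc V(u;\phi)-\sum_e\mc W_e(\phi)\Big),\qquad\mc D(\phi)=\mc C(\phi)-\langle\mc N,\phi^\perp\rangle .
\]
We want $\mc N=0$. We will instead solve
\begin{equation}\label{eq:mod}
\mc N+\mc P^*\mc D+\ms Ku=0 .
\end{equation}
The extra term $\mc P^*\mc D$ replaces the pairing of $\mc N$ with ambient fields by the first variation $\mc C$, which has better cancellation.

We have $|\Pi_u\phi-\phi^\perp|\le C(\delta^{1-\eps}\|\phi\|_{C^0}+\delta^{2-3\eps}\|\phi\|_{C^1})$ with local norms, and $|\mc E(u)|\le C\delta^{-\eps}$. The same holds for each $w^s$. Hence
\begin{equation}\label{eq:D}
|\mc D(\phi)|+|\langle u,\ms D\phi\rangle|\le[\phi]_0+\delta[\phi]_1 .
\end{equation}
Define
\[
f_z=-\Delta u+2\pi\sum_s\psi_sc_s-\mc N+\mc P^*\big(\langle u,\ms D\,\cdot\rangle-\mc D\big).
\]
Since $\|\mc E(u)+\Delta u\|_{0,\delta}\le C$, Proposition \ref{prop:conn}(ii), \eqref{eq:P2} and \eqref{eq:D} give $\|f_z\|_{0,\delta}\le C$. By \eqref{eq:P1} and \eqref{eq:D},
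\[
\langle f_z,\phi^\perp\rangle=\Big(\langle u,\ms J\phi\rangle-\frac1m\mc V(u;\phi)\Big)+\frac1m\sum_e\big(\mc W_e(\phi)+2\pi c_e\cdot d_e(\phi^\perp)\big)+O(\delta^2[\phi]_2).
\]
Stationarity of $V$ and (N1) give $|\frac1m\mc V(0;\phi)|\le C\delta^{2n}[\phi]_2$. Estimate the first term by \eqref{eq:taylor} and the second by Proposition \ref{prop:conn}(iv). It follows that $f_z$ satisfies \eqref{eq:hyp} with
\begin{equation}\label{eq:sizes}
F_1=C\La\delta^{2-2\eps},\qquad F_2=C\La\delta^2 .
\end{equation}

\textbf{Step 2:} \emph{a self-map of $\mc Z$.} For each edge put
\[
\ms M=\La I+\frac{(\bar w-b^\perp-\La c)\otimes c}{|c|^2+\La^2\delta^4}:\mc F_e\to\bigoplus_{s\in e}P_s^\perp,\qquad\varrho=\bar w-b^\perp-\ms Mc .
\]
Both are continuous in $z$. By Proposition \ref{prop:conn}(iii), $\|\ms M-\La I\|\le\La/4$ and $|\varrho|\le C\La^2\delta^2$. Thus $\kappa_e=2\pi(d_e\ms M)^{-1}$ satisfies \eqref{eq:kappa}. Define $z'$ by the linear system
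\begin{gather*}
-\Delta u'+2\pi\sum_s\psi_sc_s'+\mc P^*\langle u',\ms D\,\cdot\rangle+\ms Ku'=f_z,\\
(u_s')_{s\in e}=b'^\perp+\ms Mc'+\varrho,\qquad\vartheta_s'=\vartheta_s+(u'-w^s)^\circ .
\end{gather*}
The second equation gives $2\pi c'=\kappa_e(d_e(u')-d_e\varrho)$, and then determines $b'$. The first equation becomes
\[
\hat Au'=f_z+\sum_e\sum_{s\in e}\psi_s(\kappa_ed_e\varrho)_s .
\]
By \eqref{eq:gapphi}, the right side still satisfies \eqref{eq:hyp} with the constants \eqref{eq:sizes}. Theorem \ref{thm:lin}, applied with $\eps/2$, gives
\[
\sup|u'|\le C\La\delta^{2-5\eps/2},\qquad\delta\|\nabla u'\|_{1,\delta}+\max_e|d_e(u')|\le C\La\delta^{2-\eps/2}.
\]
Consequently $|b'|\le C\La\delta^{2-5\eps/2}$ and $|c'|+\|\vartheta_s'\|_{2,\delta}\le C\La\delta^{2-\eps/2}$. So $z'\in\mc Z$. The map $z\mapsto z'$ is continuous, and by Schauder's theorem it has a fixed point.

\textbf{Step 3:} \emph{a fixed point is a solution.} At a fixed point, \eqref{eq:mod} holds. Moreover $u-w^s$ is constant on $\partial D_s$, and $\int\psi_s(u-w^s)=0$. On $D_s$ we have $\mc N=\mc E(u)-\mc E(w^s)$. After rescaling, this is a small perturbation of $-\Delta$ applied to $u-w^s$. A harmonic function satisfying these two conditions vanishes, so
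\begin{equation}\label{eq:uw}
\|u-w^s\|_{2,\delta}\le C\delta^2\|\mc N\|_{0,\delta}.
\end{equation}
Now write
\[
\mc D(\phi)=\langle\mc N,\Pi_u\phi-\phi^\perp\rangle+\sum_s\langle\mc E(w^s),\Pi_u\phi-\Pi_{w^s}\phi\rangle .
\]
By \eqref{eq:uw}, $|\mc D(\phi)|\le\delta^{1/2}\|\mc N\|_{0,\delta}([\phi]_0+\delta[\phi]_1)$. Hence $\|\mc P^*\mc D\|_{0,\delta}\le C\delta^{1/2}\|\mc N\|_{0,\delta}$. Since $\mc C$ vanishes on $\mk k$, also $|\langle\mc N,K_j^\perp\rangle|\le C\delta^{1/2}\|\mc N\|_{0,\delta}$. The Gram matrix of the $K_j^\perp$ is uniformly positive definite by (N1). Pairing \eqref{eq:mod} with the $K_j^\perp$ therefore gives $\|\ms Ku\|_{0,\delta}\le C\delta^{1/2}\|\mc N\|_{0,\delta}$. So \eqref{eq:mod} forces $\mc N=0$, and \eqref{eq:uw} gives $u=w^s$.
\end{proof}

\subsection{Proofs of the main results}
Remove the discs of all edges from the graph $X_u$ of Theorem \ref{thm:fixed}, and attach the connectors $T_e$. By Proposition \ref{prop:conn}(i), the result $S_\delta$ is a closed $C^2$ immersed surface with zero mean curvature. It is therefore smooth.

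\begin{proof}[Proof of Theorem \ref{thm:approx}]
In Proposition \ref{prop:family}, take $\eta'$ smaller than the injectivity radius of $M$ and than half the diameter of the image of $\Sigma_0$. Let $S$ be the component of $S_\delta$ that contains the remaining part $\Sigma_0'$ of the graph over $\Sigma_0$. The discs removed from $\Sigma_0$ have total area $O(\La^{-4})$, so (i) holds for small $\delta$. Each connector lies in a small ball and has the same oriented boundary as the discs it replaces. The spheres are null-homologous. This proves (ii).

For (iii), suppose that $S$ factors through a nontrivial covering. Take a path $\gamma$ in $\Sigma_0'$ whose image has diameter greater than $2\eta'$. There is then a path $\gamma'$ in $S$ with the same image and tangent planes, and with $\gamma'(t)\ne\gamma(t)$ for all $t$. While $\gamma$ stays in a ball of radius $2\delta$, its tangent plane changes by $o(1)$. The planes of an edge are uniformly transverse. So $\gamma'$ can leave a connector only through the circle by which it entered. Outside the connectors it therefore stays on one sheet, and this sheet is $\Sigma_0$ because the spheres have diameter less than $\eta'$. We obtain two points of $\Sigma_0'$ with the same image and tangent plane. For small $\delta$ this is impossible, since $X_u\to\Sigma_0$ in $C^1$.
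\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Represent the class by a closed connected immersed surface, oriented in the integral case. By attaching small spheres with thin tubes, make its tangent planes $1/k$-dense in $G_2(M)$. Since $n\ge4$, a small perturbation makes its tangent plane map injective. Theorem \ref{thm:approx} with small $\eta$ gives a simple connected minimal surface $S_k$ in the class whose tangent planes are $3/k$-dense. The image of each $S_k$ is compact and nowhere dense, so it occurs only finitely often in the sequence. Pass to a subsequence.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:equi}]
Fix any $\Sigma_0$. The removed discs and the connectors have total area $O(m\La^{-4})$, and $u\to0$ in $C^1$. By (N1), the varifolds $m^{-1}|S_\delta|$ converge to $V$ as $\delta\to0$. Let $\eta'\to0$ in Proposition \ref{prop:family}(iii) and take a diagonal sequence.
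\end{proof}

\appendix
\section{Local minimal connectors}\label{app}

The annuli in the next lemma are classical; see Hoffman--Osserman \cite{HO}.

\begin{lemma}\label{lem:model}
If $\mk A_1$ is small enough, then for $\mathbf P\in\overline{\mk A}_1$ and $0\ne c\in\mc F(\mathbf P)$ there is a complete oriented immersed minimal surface $T(\mathbf P,c)\subset\mb R^n$ of genus zero with $r$ ends, such that:
\begin{itemize}
\item[(i)] it depends smoothly on $(\mathbf P,c)$, and $T(\mathbf P,\lambda c)=\lambda T(\mathbf P,c)$ for $\lambda>0$;
\item[(ii)] its $i$-th end is the oriented graph over $\{x\in P_i:|x|\ge C|c|\}$ of a function
\[
c_i\log(|x|/|c|)+\beta_i(\mathbf P,c)+O(|c|^2/|x|),\qquad|\beta_i|\le C|c|,
\]
with the corresponding bounds on derivatives;
\item[(iii)] it has no nonzero Jacobi field that is $O(|x|^{-3/2})$ on all ends.
\end{itemize}
\end{lemma}

\begin{proof}
If $r=2$, take
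\[
X(z)=\operatorname{Re}(t_1\alpha_1/z+t_2\alpha_2z)-c_1\log|z|,\qquad z\in\mb C\setminus\{0\},\quad|t_1|=|t_2| .
\]
This harmonic map is conformal exactly when $2t_1t_2\,\alpha_1\cdot\alpha_2=|c_1|^2$. That equation determines $X$ up to a rotation of $z$. It is an immersion because $c_1\cdot X_z\ne0$.

If $r=3$, fix distinct $p_1,p_2,p_3\in\mb C$ and take
\[
X(z)=\sum_i\Big(\operatorname{Re}\frac{t_i\alpha_i}{z-p_i}-c_i\log|z-p_i|\Big).
\]
It is regular at $\infty$ because $\sum c_i=0$. The quadratic differential $(X_z\cdot X_z)\,dz^2$ has at most double poles at the $p_i$. A quadratic differential on the sphere with at most three simple poles vanishes. So $X$ is conformal exactly when
\begin{equation}\label{eq:alg}
|c_i|^2+2t_i\alpha_i\cdot\sum_{j\ne i}\Big(\frac{t_j\alpha_j}{(p_i-p_j)^2}+\frac{c_j}{p_i-p_j}\Big)=0,\qquad i=1,2,3 .
\end{equation}
For three complex lines we have $\alpha_i\cdot\alpha_j=0$, and $\alpha_i\cdot c_j=-\alpha_i\cdot c_k\ne0$ for distinct $i,j,k$. Then \eqref{eq:alg} is an invertible diagonal linear system for $t$, and all $t_i\ne0$. Also $\alpha_1\cdot X_z\,dz$ is a nonzero multiple of $dz/((z-p_2)(z-p_3))$, which has no zero on the sphere. So $X$ is an immersion. These properties persist for nearby $\mathbf P$, by the implicit function theorem and compactness of $\{|c|=1\}$. In both cases (i) and (ii) follow from the formulas.

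Let $W$ be a Jacobi field as in (iii). Solve $\xi_{\bar z}=W\cdot X_{\bar z\bar z}/|X_z|^2$ for a vector field $\xi\partial_z$ on the sphere. The right side is H\"older continuous and vanishes at the punctures, so $\xi$ is $C^1$. Since $r\le3$, we may add a holomorphic field to make $\xi$ vanish at the punctures. Then $Y=W+2\operatorname{Re}(\xi X_z)$ satisfies $Y_z\cdot X_z=0$. It preserves both conformality and minimality to first order, so it is harmonic.

At the $i$-th puncture $Y$ has a simple pole with coefficient $\dot t_i\alpha_i$, and possibly a logarithmic term with a real coefficient $\gamma_i$. The component $\pi_{P_i}^\perp Y$ is bounded there, so $\gamma_i\in P_i$. The third order pole of $Y_z\cdot X_z$ gives $\gamma_i\cdot\alpha_i=0$, so $\gamma_i=0$. Thus $Y$ is a constant plus the variation of $X$ induced by $\dot t$, and $\dot t$ solves the linearized conformality equations. If $r=3$, then $\dot t=0$. If $r=2$, then $\dot t$ comes from rescaling $z$ by a complex number. In both cases $W$ is the normal part of a constant vector. By decay this vector lies in $\bigcap P_i=0$.
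\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:conn}]
Take normal coordinates at $y_e$ and divide all lengths by $\delta$. Index the sites of $e$ by $i$. Now
\[
|b|\le\sigma:=\delta^{1-3\eps},\qquad|c|,\ \|\vartheta_i\|_{C^{2,1/2}}\le\tau:=\delta^{1-\eps},\qquad\sigma^{5/4}\le\delta .
\]
The normal exponential map of the $i$-th sheet is a map on $P_i\times P_i^\perp$ that is $O(\delta)$-close to the identity in every $C^k$. The annuli $\Omega_i=\{x\in P_i:\frac14\le|x|\le1\}$ are uniformly separated. So after one $O(\delta)$ change of coordinates, normal graphs over these parts of the sheets become Euclidean graphs over the $\Omega_i$. The metric $g$ is then $O(\delta)$-close to the Euclidean metric in every $C^k$.

\textbf{Step 1:} \emph{the model.} Extend $\vartheta_i$ harmonically to the unit disc, and write $\vartheta_i=L_ix+\vartheta_i'$ with $\vartheta_i'=O(\tau|x|^2)$. Let $P_i'$ be the graph of $L_i$, and let $c'$ be the projection of $c$ to $\mc F(\mathbf P')$. Put
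\[
T^0=b+g(b)^{-1/2}\,T(\mathbf P',c').
\]
If $c=0$, we let $T(\mathbf P',0)$ be the disjoint union of the punctured planes $P_i'\setminus\{0\}$, and read all terms involving $c$ as zero. The surface $T^0$ is minimal for the constant metric $g(b)$. Over $\Omega_i$ it is the graph of
\[
\pi_{P_i}^\perp b+L_ix+c_i\log(|x|/|c|)+\beta_i(\mathbf P,c)+O(\delta).
\]

Let $\rho=(|c|^2+|y-b|^2)^{1/2}$, and let $C^{k,1/2}_\lambda$ be the scale invariant H\"older space of normal sections of size $O(\rho^\lambda)$. We use the following standard fact for surfaces with asymptotically flat ends \cite{LM,MaP}. For $\lambda\notin\mb Z$, the Jacobi operator $J:C^{2,1/2}_\lambda\to C^{0,1/2}_{\lambda-2}$ is Fredholm, and its cokernel is dual to its kernel at weight $-\lambda$. By Lemma \ref{lem:model}(iii), $J$ is onto for $\lambda=3/2$ and $c\ne0$.

Let $G$ be the right inverse whose range is orthogonal to $\ker J$ in $L^2(\rho^{-6})$. It depends continuously on the parameters. By scaling and compactness it is uniformly bounded. If $c=0$, separation of variables shows that $J=\Delta$ is an isomorphism between these spaces on each punctured plane, and we let $G$ be its inverse.

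\textbf{Step 2:} \emph{correction.} Truncate the ends of $T^0$ at $|x|=1$. Choose a transversal bundle equal to $P_i^\perp$ over $\Omega_i$ and to the normal bundle away from $|x|\geq\frac18$, interpolating by a fixed cutoff. Displace $T^0$ by the vector in this bundle with normal part $\varphi$, and let $\mc H(\varphi)$ be the normal part of the resulting mean curvature vector for $g$. Then
\[
\mc H(\varphi)=\mc H(0)+J\varphi+\mc R(\varphi).
\]
We have $|g-g(b)|\le C\delta\rho$, and the second fundamental form of $T^0$ is $O(1/\rho)$. So $\|\mc H(0)\|_{C^{0,1/2}_{-1/2}}\le C\delta$. Since $\rho\le C$ and the weight $3/2$ exceeds $1$, the remainder $\mc R$ has Lipschitz constant $O(\sigma)$ on the ball of radius $\sigma$ in $C^{2,1/2}_{3/2}$.

Let $\varphi_0$ be the normal part of $\chi(x/\sqrt\sigma)\vartheta_i'$ on the $i$-th end. Its norm is $O(\tau)$. Where $|x|\asymp\sqrt\sigma$ we have $J\varphi_0=O(\sigma)$. Farther out $J\varphi_0=O(\sigma^{3/2})$, because $\vartheta_i'$ is harmonic and the end has slope $O(\sqrt\sigma)$. The scaled H\"older seminorms obey the same bounds. Hence $\|J\varphi_0\|_{C^{0,1/2}_{-1/2}}\le C\sigma^{5/4}\le C\delta$.

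Let $\operatorname{Ext}$ extend sections across the circles $|x|=1$ by reflection and a cutoff. By the contraction principle, the equation
\begin{equation}\label{eq:contr}
\varphi_1=-G\operatorname{Ext}\big(\mc H(0)+J\varphi_0+\mc R(\varphi_0+\varphi_1)\big)
\end{equation}
has a unique solution of norm at most $C\delta$. Displacing by $\varphi_0+\varphi_1$ gives the immersed minimal surface $T_e$. If $c=0$, each component extends across its puncture as a $C^{1,1/2}$ weak solution of the minimal surface system, and is therefore a smooth disc.

Over $\Omega_i$, the surface $T_e$ is the graph of a function
\[
\tilde w_i=a_i+\vartheta_i+c_i\log|x|+O_{C^{2,1/2}}(\delta),\qquad a_i:=\pi_{P_i}^\perp b+c_i\log(1/|c|)+\beta_i(\mathbf P,c).
\]
Set $w^i=\chi\tilde w_i+(1-\chi)(a_i+\vartheta_i)$. Then
\[
w^i=a_i+\vartheta_i+c_i\chi\log|x|+O_{C^{2,1/2}}(\delta).
\]
After scaling back, this gives (ii) and (iii). For (iii), note that $(1-\eps)\La\le\log(1/|c|)\le\La$ when $|c|\ge\delta$, while all terms involving $c$ are $O(\La\delta)$ when $|c|\le\delta$.

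For continuity, take a convergent sequence of parameters. A subsequence of the $\varphi_1$ converges locally in $C^{2,1/4}$. If the limit of $c$ is nonzero, the limit section solves \eqref{eq:contr} by continuity of $G$. If $c\to0$, the convergence takes place on the punctured planes. The limit then obeys the weighted bound and solves the limiting differential equation, so it solves \eqref{eq:contr} because $\Delta$ is injective in that space. Uniqueness in \eqref{eq:contr} completes the proof of (i).

\textbf{Step 3:} \emph{balancing.} The minimal surface $T_e$ and the graphs of the $w^i$ have the same boundary and conormal. By the first variation formula,
\begin{equation}\label{eq:flux}
\mc W_e(\phi)=\sum_i\int_{X_{w^i}}\dv\phi-\int_{T_e}\dv\phi ,
\end{equation}
where the divergences are tangential. This vanishes for Killing fields. In the original normal coordinates, split $\phi$ into its affine Taylor polynomial at $y_e$ and a remainder. By (ii), the remainder contributes $O(\delta^4\|\phi\|_{C^2})$ to the left side of (iv). So assume that $\phi$ is affine, with $\|\phi\|_{C^1}\le1$ and linear part $L$. By \eqref{eq:gapphi}, the term $c\cdot d_e(\phi^\perp)$ is $O(\delta^{4-\eps})$. It remains to show that \eqref{eq:flux} is $O(\delta^2\tau^2\La)$.

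In the dilated normal coordinates, the integral over a surface with unit tangent $2$-vector $\vec S$ is $\delta^2$ times the Euclidean integral of $\tr_{\vec S}L+\ms F(y,\vec S)$, where $\|\ms F\|_{C^1}\le C\delta$. Let $t=|x-\pi_{P_i}b|$. Discard the core of $T_e$ and the parts of all graphs where $t\le C\tau$. These have area $O(\tau^2)$. What remains of the $i$-th end, and of the graph of $w^i$, is parametrized by a map within $C\tau\La$ of $x\mapsto x+\pi_{P_i}^\perp b$, with differential within $C\tau/t$ of the inclusion. Hence the two integrals of $\ms F$ differ by $O(\delta\tau\La)$.

There is a constant $2$-form $\omega_i$ with $\tr_{\vec S}L=\omega_i(\vec S)+O(|\vec S-\vec P_i|^2)$. The quadratic error integrates to $O(\tau^2\La)$. The two pieces have the same outer boundary, and their inner boundaries have length $O(\tau)$. By Stokes' theorem, the two integrals of $\omega_i$ differ by $O(\tau^2)$. This proves (iv).
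\end{proof}

\begin{thebibliography}{99}
\bibitem{Fre} D. Freedman, \emph{Another note on the Borel--Cantelli lemma and the strong law, with the Poisson approximation as a by-product}, Ann. Probab. 1 (1973).
\end{thebibliography}

\end{document}
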